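\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.4cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corA}{Corollary A}
\theoremstyle{definition}
\newtheorem*{rmk}{Remark}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}\newcommand{\F}{\mathbb F}\newcommand{\T}{\mathbb T}
\newcommand{\cO}{\mathcal O}\newcommand{\cG}{\mathcal G}\newcommand{\cP}{\mathcal P}
\newcommand{\sL}{\mathscr L}\newcommand{\bG}{\mathbf G}\newcommand{\bM}{\mathbf M}
\newcommand{\sV}{\mathsf V}\newcommand{\sW}{\mathsf W}\newcommand{\sT}{\mathsf T}
\newcommand{\rH}{\mathrm H}\newcommand{\Fr}{\mathrm{Fr}}\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Sel}{Sel}
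\DeclareMathOperator{\Rel}{Rel}\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\loc}{loc}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Log}{Log}\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}
\title{Kolyvagin's conjecture at every prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E/\Q$ be an elliptic curve, and let $K$ be an imaginary quadratic field of discriminant less than $-4$ in which the bad primes of $E$ split. We prove Kolyvagin's conjecture that the $p$-adic system of derived Heegner classes of $E/K$ is non-zero, for every prime $p$. The prime may be split, inert or ramified in $K$, it may equal $2$, and there is no condition on the reduction of $E$ or on $E[p]$.

We first treat an auxiliary field in which $p$ splits, using theta congruences on $\mathrm U(3,1)$. We then change the field, by realising derived Heegner points as toric periods of automorphic forms that are supercuspidal at the Kolyvagin primes.
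\end{abstract}
\maketitle

\section*{Introduction}

Let $E/\Q$ be an elliptic curve of conductor $N$ and let $p$ be a prime. Kolyvagin \cite{Kol} conjectured that the classes he derived from Heegner points over an imaginary quadratic field $K$ never all vanish. Burungale, Castella, Grossi and Skinner \cite{BCGS} deduced this from an anticyclotomic Main Conjecture when $p$ is odd, good ordinary and split in $K$, and $E(K)[p]=0$. We prove the conjecture for all $p$, and no Main Conjecture is used.

\subsection{Main results}

Let $K$ have discriminant $-D_K$, and suppose that
\begin{equation}\label{heeg}
\text{$D_K>4$, and all the prime factors of $N$ split in $K$.}\tag{Heeg}
\end{equation}
Fix a modular parametrisation $\varphi:X_0(N)\to E$ with $\varphi(\infty)=0$, and an ideal of $\cO_K$ with quotient $\Z/N\Z$. For $n$ prime to $N$ these give a Heegner point $P[n]\in E(K[n])$ over the ring class field of conductor $n$.

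A \emph{Kolyvagin prime} is a prime $\ell\nmid Np$, inert in $K$, such that $p$ divides $\ell+1$ and $a_\ell$. Let $\mathcal N$ be the set of their squarefree products. For $n\in\mathcal N$, let $\nu(n)$ be the number of prime factors of $n$, and let $p^{M(n)}$ be the largest power of $p$ dividing $\ell+1$ and $a_\ell$ for all $\ell\mid n$. Choose generators $\sigma_\ell$ of $\Gal(K[\ell]/K[1])$, and put
\[
D_n=\prod_{\ell\mid n}\sum_{j=1}^{\ell}j\sigma_\ell^j,\qquad P_n=\sum_s sD_nP[n],
\]
where $s$ runs over representatives of $\Gal(K[1]/K)$. The point $P_n$ is Galois invariant modulo $p^{M(n)}$, and the groups $E(K[n])[p^\infty]$ have bounded order. So the Kummer class of $P_n$, multiplied by a fixed power of $p$, descends to a class $\kappa_n\in\rH^1(K,E[p^{M(n)}])$. In the setting of \cite{BCGS} no multiplication is needed.

\begin{thmA}[Kolyvagin's conjecture]
Let $E/\Q$ be an elliptic curve, let $K$ satisfy \eqref{heeg}, and let $p$ be any prime. There are integers $r,c\ge0$ with the following property. For every $m\ge c$ there is an $n\in\mathcal N$ with $\nu(n)=r$ and $M(n)\ge m$ such that $P_n$ has order at least $p^{m-c}$ in $E(K[n])/p^mE(K[n])$. In particular,
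\[
\kappa_n\ne0\quad\text{for some }n\in\mathcal N.
\]
\end{thmA}

The uniformity in $m$ is Kolyvagin's strong form of the conjecture (see \cite[\S1]{Sun} for the two formulations). Let $r^\pm$ be the coranks of the eigenspaces of complex conjugation on $\Sel_{p^\infty}(E/K)$. Kolyvagin's structure theorem \cite[Thm.~4]{Kol} now gives the following.

\begin{corA}
Suppose that \eqref{heeg} holds, that $p$ is odd, and that $G_K\to\mathrm{Aut}(T_pE)$ is surjective. Then
\[
\min\{\nu(n):\kappa_n\neq0\}=\max\{r^+,r^-\}-1.
\]
\end{corA}

\begin{rmk}
The proof loses bounded powers of $p$ throughout. It does not determine $c$, and so it does not address W.~Zhang's refinement of the conjecture in terms of Tamagawa numbers.
\end{rmk}

\subsection{Strategy}

Choose an auxiliary imaginary quadratic field $K_1$ in which the primes dividing $2pND_K$ split. Let $A$ be either $E$ or its twist $E^K$ by $K$. The proof has three steps.
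\begin{enumerate}
\item[(A)] Twist $A/K_1$ by ring class characters ramified at $r$ Kolyvagin primes, and let the primes tend to $-1$ in $\Z_p$. The logarithms of Heegner points converge to an analytic function $\sL(z_1,\dots,z_r)$. Congruences between a theta lift and cusp forms on $\mathrm U(3,1)$ show that, for suitable primes, the zeros of $\sL$ near the origin lie on the coordinate hyperplanes (Theorem~\ref{converse}).
\item[(B)] Kolyvagin's relations show that $\sL$ vanishes simply along each hyperplane. So $\sL/z_1\cdots z_r$ is non-zero at the origin, where its value is the logarithm of a derived point (Theorem~\ref{split}).
\item[(C)] Modulo one more Kolyvagin prime, the derived points for $K$ and for $K_1$ become toric periods of a single eigenform modulo $p^m$ on a definite quaternion algebra. In characteristic zero, Waldspurger's formula relates these periods, because an $L$-function over $KK_1$ can be factored over $K$ or over $K_1$. A bound for an adjoint Selmer group allows us to reduce this relation modulo $p^m$. This carries the non-vanishing from $K_1$ to $K$ (\S\S\ref{ss:periods}--\ref{ss:end}).
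\end{enumerate}

\subsection{Relation to previous works}

\subsubsection*{Earlier cases of the conjecture}
W.~Zhang \cite{Zha} treated good ordinary primes $p\ge5$ with $p\nmid D_K$, under surjectivity and ramification hypotheses on $E[p]$. Sweeting \cite{Swe} weakened these hypotheses for $p\nmid 2ND_K$. The method of \cite{BCGS} also covers many Eisenstein primes. Castella--Sano \cite{CS} developed it for the refined conjecture, and Kim \cite{Kim} and Lei--Zhao \cite{LZ} treat good non-ordinary primes through signed Main Conjectures. Sun \cite{Sun} obtains cases with $p=2$ under conditions on the Galois image and at the bad primes. As in \cite{BCGS}, we work with characters close to the trivial one. The use of ultraprimes follows \cite{Swe}.

\subsubsection*{Comparison with \cite{OA}}
The plan of step (A) is that of OpenAI's announced proof of the $p$-converse theorem for odd $p$ \cite{OA}, as explained by Burungale--Tian \cite{BT}. Tame characters, the theta lift to $\mathrm U(3,1)$ over a real quadratic field, the square identity for its constant term and the lifting to cusp forms all appear there. That work uses one split auxiliary prime, in Selmer corank one. We need arbitrarily many inert primes, and also $p=2$. We therefore prove the version required here, and we use no result of \cite{OA}. Our version avoids differential operators, and it obtains the non-vanishing of the theta lift from \cite{CV}.

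Step (C) is the one that reaches inert and ramified primes. Reducing Heegner points to definite quaternion algebras goes back to Gross, Bertolini--Darmon and Cornut. The Koszul argument in Lemma~\ref{lift} is adapted from Brochard's proof of de Smit's conjecture \cite{Bro}.

\section{Heegner points and tame anticyclotomic twists}

\subsection{Auxiliary fields}\label{ss:fields}

Fix an isomorphism $\C\simeq\C_p$. Put $V=T_pE\otimes\Q_p$, and let $\epsilon$ be the cyclotomic character. Choose primes $q_1\equiv q_2\equiv-1\pmod{8pND_K}$ with $q_2\equiv1\pmod{q_1}$, and put
\[
K_j=\Q(\sqrt{-q_j}),\qquad L=K_1K_2,\qquad F=\Q(\sqrt{q_1q_2}).
\]
Then $L/F$ is unramified at all finite places, the primes dividing $2pND_K$ split completely in $L$, and $q_2$ splits in $K_1$. In particular $L$ contains no field of complex multiplication of $E$, so $V|_{G_L}$ is absolutely irreducible.

Let $\mathcal X$ be the group generated by the quadratic characters $\eta_K,\eta_1,\eta_2$ of $K,K_1,K_2$. If $w_E$ is the root number of $E$, then that of $E^\eta$ is $w_E\eta(-1)$ for $\eta\in\mathcal X$. All the bad primes of $E^\eta$ split in $K_1$.

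Fix a finite set $S_F$ of primes of $F$ that split in $L$. We require that it contain the primes above $2pND_Kq_2$, and that the primes of $L$ above it generate the class group. Let $S$ consist of $q_1$ and the rational primes below $S_F$.

Let $L_\infty/L$ be the anticyclotomic $\Z_p^2$-extension, with group $\Gamma$, and put $\Omega=KL_\infty(E[p^\infty])$. Fix $\tau\in G_{K_2}$ which acts on $KK_1(E[p^\infty])$ as a complex conjugation $c$, and such that $\tau^2\ne1$ in $\Gamma$. To find it, take $c\iota$, where $\iota$ is an inertia element at $q_2$ that is non-trivial on $K_2$. Conjugating $\iota$ by $h\in G_{K_2}$ changes the image of $c\iota$ in the anticyclotomic $\Z_p$-quotient of $G_{K_2}$ by $h^{-2}$, so this image can be made non-trivial.

\subsection{Ultraprimes}

Fix a non-principal ultrafilter on the indices $i\ge1$. Limits and the words ``almost all'' refer to it, and \emph{bounded} means bounded independently of $i$. We often suppress $i$. The letter $m$ denotes a sequence $m_i\to\infty$, which may be replaced by a slower one when convenient. The letter $\Phi$ denotes a finite extension of $\Q_p$, with ring of integers $\cO$.

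A \emph{Kolyvagin ultraprime} $\ell$ is a sequence of distinct primes, with Frobenius elements $\Fr_\ell$ whose restrictions to $\Omega$ tend to $\tau$. Thus $\ell\to-1$ and $a_\ell\to0$ in $\Z_p$. The primes are inert in $K$, $K_1$ and $F$, and split in $L/F$. We write $\sigma_\ell$ for a generator of tame inertia. A finite set $n$ of ultraprimes is identified with its product.

For a number field $k$, let $\bG_k$ be the ultrapower of $G_k$. A function from $\bG_k$ to a finite-dimensional $\Phi$-space is \emph{admissible} if it is the limit of uniformly bounded continuous functions on the Galois groups unramified outside $S$ and $n$. For an admissible representation $X$, let $\rH^1_n(k,X)$ be the space of admissible cocycles modulo coboundaries. Local cohomology at $\ell$ is defined in the same way.

Equivalently, choose a lattice, take the ultraproduct of the cohomology groups of its reduction modulo $p^j$, pass to the inverse limit over $j$, and invert $p$. For fixed $j$ these groups have bounded order. Hence local duality, Poitou--Tate duality and the Greenberg--Wiles formula pass to the limit from finite coefficients (cf.~\cite{Swe}).

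Let $X$ be a representation of $\Gal(\Omega/\Q)$ on which $\tau^2=1$, with $\tau$-eigenspaces $X^\pm$. Then
\[
\rH^1(\Q_\ell,X)\simeq X^+\oplus X^-,\qquad c\mapsto(c(\Fr_\ell)^+,c(\sigma_\ell)).
\]
The first summand is the unramified subspace, and we call the second \emph{transverse}. They are the cohomology of the local summands $X^+$ and $X^-$. So each is the annihilator of its counterpart for $X^*(1)$.

If $E$ has no complex multiplication, put $W=\ad^0V$. Otherwise write $\ad^0V=W\oplus\eta_{\rm CM}$, with $W$ irreducible of dimension two. In both cases $\dim W^+=1$.

\begin{lemma}\label{cheb}
Let $c_j\in\rH^1_n(\Q,X_j)$ be finitely many non-zero classes, where each $X_j$ is $W$, $W(1)$ or $V\otimes\eta$ with $\eta\in\mathcal X$. There is a Kolyvagin ultraprime $\ell\notin n$ with $\loc_\ell c_j\ne0$ for all $j$.
\end{lemma}

\begin{proof}
Let $\mathbf H$ be the kernel of the limit map $\bG_\Q\to\Gal(\Omega/\Q)$. The Lie algebra of the target is reductive, and it acts semisimply on $X_j$ without invariants. Hence $\rH^1(\Omega/\Q,X_j)=0$, and $c_j(\mathbf H)$ spans the irreducible representation $X_j$. The function
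\[
h\mapsto c_j(\tau h)^+=c_j(\tau)^++c_j(h)^+
\]
therefore vanishes on at most one coset of a subgroup of infinite index in $\mathbf H$. Finitely many such cosets do not cover a group, so choose $h=(h_i)$ outside them. By the \v Cebotarev theorem, choose the $i$th prime with Frobenius sufficiently close to $\tau h_i$.
\end{proof}

\begin{lemma}\label{gens}
For each $i$, let $\rho_i$ be a product of finitely many continuous representations $G_k\to\GL_d(\overline\Q_p)$ unramified outside $S$ and $n$. Suppose that they all have the same semisimplified reduction, independent of $i$. Let $\T_i$ be the $\cO$-algebra generated by the coefficients of the characteristic polynomials of $\rho_i$. Then the algebra $\T_i$ and the $\T_i$-module $\T_i[\rho_i(G_k)]$ have bounded numbers of generators.
\end{lemma}

\begin{proof}
Each $\rho_i$ factors through a pro-$p$ extension of a fixed number field, ramified at boundedly many primes. Its image is thus a quotient of a fixed finitely generated free profinite group, on which only finitely many residual determinants occur. Their universal deformation rings are Noetherian \cite[\S3]{Che}, and the universal Cayley--Hamilton algebras are finite over these rings \cite[Prop.~3.6]{WE}.
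\end{proof}

\subsection{Selmer groups}

Let $\Rel(X,n)\subset\rH^1_n(\Q,X)$ consist of the classes that are transverse at $n$. Let $\Str(X,n)$ be the subspace of classes trivial at $p$, and $\Sel(X,n)$ the subspace satisfying the Bloch--Kato conditions at $S$. Recall that $\rH^1(\Q_q,V\otimes\eta)$ is zero for a fixed prime $q\ne p$. For $q=p$ it is a hyperbolic plane, and $\rH^1_f$ is one of its two isotropic lines.

By Lemma~\ref{cheb} we can fix ultraprimes $\ell_1,\ell_2,\dots$ with the following property.
\begin{itemize}
\item[(gen)] If $n\subset\{\ell_1,\dots,\ell_{j-1}\}$ and $X$ is as in Lemma~\ref{cheb}, then $\loc_{\ell_j}$ is non-zero on each non-zero space among $\Rel(X,n)$, $\Sel(X,n)$ and $\Str(X,n)$.
\end{itemize}
From now on all ultraprimes belong to this sequence.

\begin{prop}\label{core}
There is an $r_0\ge1$ such that, if $\nu(n)\ge r_0$ and $\eta\in\mathcal X$, then $\Rel(V\otimes\eta,n)$ maps isomorphically onto an isotropic line of $\rH^1(\Q_p,V\otimes\eta)$. This line is $\rH^1_f$ if and only if $w_E\eta(-1)(-1)^{\nu(n)}=-1$.
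\end{prop}

\begin{proof}
We omit $V\otimes\eta$ from the notation. By global duality the image of $\Rel(n)$ at $p$ is always an isotropic line. Let $\ell$ come later in the sequence than the members of $n$. Some class in $\Rel(n)$ is non-zero at $\ell$. Reciprocity against this class shows that $\Str(n\ell)$ is the kernel of $\loc_\ell$ on $\Str(n)$. By (gen), its dimension is $\max\{0,\dim\Str(n)-1\}$. This proves the first assertion.

The Selmer group relaxed at $\ell$ maps onto an isotropic line of $\rH^1(\Q_\ell,V\otimes\eta)$, which is either unramified or transverse. So $\dim\Sel(n\ell)=\dim\Sel(n)\pm1$. The $p$-parity theorem \cite[Thm.~1.4]{DD} says that $(-1)^{\dim\Sel(1)}=w_E\eta(-1)$, and the second assertion follows.
\end{proof}

\begin{prop}\label{adj}
There are arbitrarily large $r$ with the following property. Put $n=\ell_1\cdots\ell_r$ and $\ell'=\ell_{r+1}$. For either sign $s$, the space of classes $c\in\Sel(\ad^0V,n\ell')$ with $c(\sigma_{\ell'})(\tau-s)=0$ in $\mathrm{End}(V)$ has dimension at most $r$.
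\end{prop}

\begin{proof}
In the Greenberg--Wiles formula for $W$, the terms at $p$ and $\infty$ cancel. Thus
\[
\dim\Sel(W,n)-\dim\Sel(W(1),n)=\nu(n)(\dim W-2)\ge0.
\]
If $\Sel(W(1),n)\neq0$, both spaces are therefore non-zero at the next ultraprime $\ell$. Since $\dim W^+=1$, reciprocity shows that $\Sel(W(1),n\ell)$ is the kernel of $\loc_\ell$ on $\Sel(W(1),n)$, which is strictly smaller. Hence $\Sel(W(1),\ell_1\cdots\ell_r)=0$ for infinitely many $r$.

The conditions on $c$ place $\loc_{\ell'}c$ in a line consisting of nilpotent matrices. Without complex multiplication, choose $r$ with $\Sel(W(1),n)=0$. Then $\Sel(W,n)$ has dimension $r$, and the kernel of $\loc_{\ell'}$ on it has dimension $r-1$. This gives the bound.

With complex multiplication, choose $r$ with $\Sel(W(1),n\ell')=0$, so that $\Sel(W,n\ell')=0$. Then $c$ has values in the line $\eta_{\rm CM}$, which contains no non-zero nilpotent matrix. So $c$ is unramified outside $n$. By finiteness of the class group, it is determined by the $r$ values $c(\sigma_\ell)$.
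\end{proof}

\subsection{Anticyclotomic twists}

Let $h$ be the class number of $K_1$. Define $\log_\ell:G_{K_1}\to\Z/(\ell+1)$ by $g^h=\sigma_\ell^{\log_\ell g}$ on $K_1[\ell]$. For small $z=(z_\ell)_{\ell\mid n}$ with coordinates in $\Phi$, put
\[
\psi_z=\exp\Bigl(\sum_{\ell\mid n}z_\ell\log_\ell\Bigr).
\]
For each $i$ this is a ring class character with values in $(\cO/p^m)^\times$. In the limit it is an admissible character of $\bG_{K_1}$.

Ring class fields are generalised dihedral over $\Q$, so $\Fr_\ell^2$ acts trivially on $V\otimes\eta\psi_z$. We call a class $c$ over $K_1$ \emph{transverse} at $\ell$ if $c(\Fr_\ell^2)=0$. For $z=0$ this agrees with the earlier definition, under the decomposition by $\Gal(K_1/\Q)$. If $z_\ell\ne0$, every class is transverse at $\ell$. Indeed $\Fr_\ell^2$ and $\sigma_\ell$ commute in the limit, which gives $(\psi_z(\sigma_\ell)-1)c(\Fr_\ell^2)=0$.

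\begin{lemma}\label{near}
Fix $\Phi$, $\eta\in\mathcal X$, a set $n$ with $\nu(n)\ge r_0$, and $\ell\notin n$. For all sufficiently small $z$, a class $c\in\rH^1_n(K_1,V\otimes\eta\psi_z)$ that is transverse at $n$ vanishes in each of the following cases:
\begin{enumerate}
\item[(a)] $c$ is trivial at one of the two primes above $p$;
\item[(b)] $c$ is transverse at $\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $z=0$, the class $c$ lies in $\Rel(V\otimes\eta,n)\oplus\Rel(V\otimes\eta\eta_1,n)$. By Proposition~\ref{core}, the two summands map to different lines at $p$, which gives (a). Each of these lines changes when $n$ is replaced by $n\ell$, which gives (b).

Suppose there are counterexamples with $z\to0$. Normalise their cocycles to have supremum norm one and to vanish at a fixed $g$ for which $g-1$ is invertible on $V\otimes\eta$. Modulo each $p^j$ they eventually lie in one finite set. A subsequence thus converges to a non-zero cocycle for $z=0$, which is not a coboundary because it vanishes at $g$. Transversality passes to the limit. So does triviality at a prime above $p$, because $\rH^0(\Q_p,V\otimes\eta)=0$. This is a contradiction.
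\end{proof}

\subsection{The $p$-adic $L$-function}

Let $A=E^\eta$ with $\eta\in\mathcal X$. Let $\varphi_A$ be a modular parametrisation sending $\infty$ to $0$, let $\pi$ be the unitary automorphic representation of $A$, and let $P_A[n]\in A(K_1[n])$ be its Heegner points for $K_1$. Let $\mathfrak p\mid p$ be the prime of $K_1$ given by $\C\simeq\C_p$. We choose the ideal defining the Heegner points to be prime to $\bar{\mathfrak p}$. On $A(\Q_p^{\rm ur})$ put
\[
\Log_A=p^{-1}\log_A\circ\,\mathcal E(\Fr),\qquad
\mathcal E(X)=\begin{cases}p-a_p(A)X+X^2&\text{if $A$ has good reduction at $p$,}\\ p-a_p(A)X&\text{otherwise.}\end{cases}
\]
A fixed multiple of $\mathcal E(\Fr)$ maps $A(\Q_p^{\rm ur})\otimes\Z_p$ into a subgroup of the formal group on which $\log_A$ is an isomorphism onto a lattice. In particular $\Log_A$ is bounded.

Put $\cG_n=\Gal(K_1[np^\infty]/K_1)$. A \emph{classical character} is an anticyclotomic Hecke character $\chi$ of infinity type $(1,-1)$ and conductor dividing $np^\infty$. We write $\hat\chi$ for its $p$-adic avatar, and $\chi_p$ for its component at the prime above $p$ where $\ord_p\chi_p(p)=1$. We call $\chi$ \emph{very ramified} if it ramifies at every $\ell\mid n$ and its conductor at $p$ exceeds a large fixed bound.

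\emph{Measures} are always required to have bounded norm, so they can be evaluated at $\psi_z$ modulo $p^m$. For two functions of $\chi$, the symbol $\doteq$ denotes equality up to a factor $C_n\hat\chi(g_n)$, with $g_n\in\cG_n$ and $C_n^{\pm1}$ bounded. The next result is the construction of \cite{BDP,CH} (see also \cite{LZZ}). We recall it in order to see that it is uniform in $n$ and valid for every $p$.

\begin{prop}\label{bdp}
There is a measure $\sL_{A,n}$ on $\cG_n$ with the following properties.
\begin{enumerate}
\item[(i)] The fibre over $s\in\Gal(K_1[n]/K_1)$ has mass $\Log_A(sP_A[n])$.
\item[(ii)] For very ramified $\chi$ we have $\sL_{A,n}(\hat\chi)^2\doteq\varepsilon(\frac12,\pi_p\otimes\chi_p)L(A/K_1,\chi,1)$.
\item[(iii)] The image of $\sL_{A,1}$ on the $\Z_p$-quotient of $\cG_1$ is non-zero.
\end{enumerate}
\end{prop}

\begin{proof}
A Heegner point $x$ of conductor $n$ is a canonical lift, and its level structure at $p$ is multiplicative. Let $t$ be a Serre--Tate coordinate on its residue disc. By the $q$-expansion principle, the differential $d(\log_A\circ\,\varphi_A)$ has the form $(\int_{\Z_p}t^a\,d\mu_x(a))\,dt/t$, with $\mu_x$ bounded. The fibres of $\cG_n\to\Pic(\cO_n)$ are $\Z_p^\times$-torsors, and $\sL_{A,n}$ is obtained by placing $a^{-1}\mu_x|_{\Z_p^\times}$ on the fibre corresponding to $x$.

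Write $G(t)=\log_A\varphi_A(t)$. The mass of the fibre is $G(1)-p^{-1}\sum_{\zeta^p=1}G(\zeta)$. The points $t=\zeta$ form the divisor $U_p(\Fr\,x)$, so the Hecke relation at $p$ gives (i).

Up to a CM period, $\sL_{A,n}(\hat\chi)$ is the toric period against $\chi$, summed over $\Pic(\cO_n)$, of the vector that is new away from $p$ and has Kirillov function $\chi_p^{-1}1_{\Z_p^\times}$ at $p$. Apply Waldspurger's formula \cite{Wal} to this vector and its translate by an element that normalises the torus and inverts it. At a split prime, the local functional equation gives the factor $\varepsilon(\frac12,\pi_q\otimes\chi_q)$, which is $\doteq1$ for $q\ne p$. At $\ell\mid n$ the normalised local integral is $\doteq\ell/(\ell+1)^2$, and the denominator cancels on passing from integrals to sums. The other local factors are $\doteq1$ (see \cite[\S3]{CST}). This proves (ii).

Let $\chi$ be of finite order and ramified at $p$. Fourier inversion on the roots of unity expresses $\sL_{A,1}(\chi)$ as a non-zero multiple of the logarithm of the $\chi$-component of the Heegner point attached to the same local vectors, which are test vectors. By Mazur's conjecture, in the form of \cite[\S1.3]{CV} which allows $p$ to divide the level, this component is non-zero for infinitely many characters of the $\Z_p$-quotient. Its sum over the conjugates of $\chi$ is a point of infinite order, so it has non-zero logarithm. This proves (iii).
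\end{proof}

\section{Theta congruences on $\mathrm U(3,1)$}

\subsection{Set-up}

We keep $A$ as above, and put $A'=A^{\eta_2}$ and $V_A=T_pA\otimes\Q_p$. This section proves the following.

\begin{thm}\label{converse}
Fix $\Phi$, and let $\nu(n)\ge r_0$. If $z$ is sufficiently small and no $z_\ell$ is zero, then $\sL_{A,n}(\psi_z)$ does not tend to $0$.
\end{thm}

Let $\sW=L^2$ with its standard hermitian form, and let $H=\mathrm U(\sW)$. Let $\sV=\sV_0\oplus\sV_1$ be the following skew-hermitian space. The plane $\sV_0=Le_1\oplus Le_2$ is $\sW$ with its form multiplied by $\delta=\pm1/\sqrt{-q_1}$, and $\sV_1=Le_3\oplus Le_4$ is hyperbolic. Then $\mathrm U(\sV_0)=H$, and $G=\mathrm U(\sV)$ has signature $(3,1)$ at both real places.

We use the Weil representation of $G\times H$ attached to $\Hom_L(\sW,\sV)$, with the standard additive character and trivial splitting characters, and likewise for $\sV_0$ and $\sV_1$. At a finite non-split place we always use the vector of a self-dual lattice, which is fixed by hyperspecial subgroups. The choice of $\delta$ makes $\cO_{L_v}^2\subset\sV_0$ self-dual at all such places. At a split place $v$, a choice of $w\mid v$ identifies the representation with
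\[
\omega(g,h)\phi(x)=|\det g|^{-1}|\det h|^2\phi(g^{-1}xh),\qquad x\in M_{4\times2}(F_v).
\]
We write $x'$ for the top $2\times2$ block of $x$, and $x_3,x_4$ for the other rows.

At the real places we use the Gaussian. The group $H(F_\infty)$ acts on it by a power $\pm1$ of the determinant, which is the same for $\sV$ and $\sV_0$. Anticyclotomic characters of $L$ are viewed as characters of $H(\A_F)$, through the determinant and Hilbert's Theorem 90. We choose the sign of $\delta$ so that the classical characters, composed with $N_{L/K_1}$, cancel the action on the Gaussian. In this section we also call classical their products with ring class characters of $L$ of conductor dividing $np^\infty$. A function of $\chi$ \emph{is a measure} if it is the integral of $\hat\chi$ against a measure.

The adjoint group of $H$ is that of the quaternion algebra over $F$ ramified exactly at the real places. We now write $\pi$ also for the space of forms in the transfer of $\pi_F$ to this algebra that are spherical at the non-split places, restricted to $H(\A_F)$. Restriction is injective, since $\pi_F$ is not dihedral for $L/F$. Any form on $H$ that is spherical at the non-split places and isotypic for $\pi\chi$ at the split places lies in $\pi\chi$. To see this, untwist it, extend it by zero to the adjoint group, and apply strong multiplicity one over $L$.

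\subsection{The binary theta lift}

Let $\theta^0_\phi$ be the theta lift from $H$ to $\mathrm U(\sV_0)=H$. At a split place, the lift of a tempered representation $\varrho$ of $\GL_2$ to $\GL_2$ is $\varrho$, with multiplicity one, and its lift to $\GL_4$ is $\varrho\times1_{\GL_2}$ \cite{Min}. Hence on $\pi\chi$ we have
\begin{equation}\label{binary}
\theta^0_\phi=b(\chi)\bigotimes_{v\text{ split}}Z_v(\phi_v),\qquad
Z_v(\phi_v)=\frac{1}{L(\frac12,\pi_v\chi_w)}\int_{\GL_2(F_v)}\phi_v(h)|\det h|\,(\pi_v\chi_w)(h)\,dh,
\end{equation}
for a scalar $b(\chi)$. Here $\GL_2(\cO_v)$ has volume one.

\begin{lemma}\label{square}
There is a constant $C\ne0$, independent of $n$ and $\chi$, such that
\[
b(\chi)^2=C\,L(\tfrac12,\pi_L\otimes\chi)\prod_{v\text{ \rm split}}\varepsilon(\tfrac12,\pi_v\chi_w).
\]
\end{lemma}

\begin{proof}
In the Rallis inner product formula \cite{GQT}, the normalised local integral at a split place is $Z_v(\phi_v)^*Z_v(\phi_v)$. The data at the other places are fixed. So $|b(\chi)|^2$ is a fixed multiple of $L(\frac12,\pi_L\otimes\chi)$.

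Conjugate transposition on $\Hom_L(\sW,\sV_0)=M_2(L)$ reverses the symplectic form and exchanges the two copies of $H$. It induces an antilinear map $\phi\mapsto\phi^\dagger$ such that $\theta^0_{\phi^\dagger}$ is the adjoint of $\theta^0_\phi$. Up to a fixed scalar, this map preserves our vectors at the non-split and real places, and at a split place it is the Fourier transform of $\bar\phi_v$. The local functional equation \cite{GJ} reads $Z_v(\phi_v)^*=\varepsilon(\frac12,\pi_v\chi_w)Z_v(\phi_v^\dagger)$. So $b(\chi)$ is a fixed multiple of $\overline{b(\chi)}\prod_v\varepsilon(\frac12,\pi_v\chi_w)$, and the lemma follows.
\end{proof}

\subsection{The Igusa tower}

The locally symmetric varieties of $G$ are unions of components of moduli spaces of abelian eightfolds with $\cO_L$-action and homology $\sV$. Let $\underline\omega$ be the Hodge bundle. A form of weight $k$ is a section of $(\det\underline\omega)^k$. A form of weight $(k,\ad)$ is a section of $(\det\underline\omega)^k\otimes\mathcal A$. Here $\mathcal A$ is the tensor product, over the two real places, of the traceless endomorphisms of the rank three summand of $\underline\omega$.

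The \emph{standard cusp} is that of the line $Le_4$. Its abelian part has complex multiplication by $K_1$, so its $p$-divisible group is \'etale at one prime of $K_1$ above $p$. For $v\mid p$ we take $w$ above that prime. The Tate module of the formal group at this cusp is
\[
\sV^\circ=\bigoplus_{v\mid p}\bigl(\cO_we_4\oplus\cO_{\bar w}\langle e_1,e_2,e_4\rangle\bigr).
\]
At each split place, let $Q\subset\GL_4$ be the stabiliser of the line through $e_4$, let $\mathsf N$ be its unipotent radical, and put $t_a=\mathrm{diag}(1,1,1,a)$.

We use the following levels. At $v\in S_F$, take the elements of $\GL_4(\cO_v)$ that lie in $\mathsf N$ modulo a high power of $v$. At $v\mid n$, take the elements congruent modulo $v$ to $\left(\begin{smallmatrix}a&0\\ *&*\end{smallmatrix}\right)$ with $a\in\mathrm{SL}_2$. Elsewhere the level is hyperspecial.

The \emph{Igusa locus} consists of the ordinary points at which $\sV^\circ$ is the Tate module of the formal group. It meets every component. At infinite level $\underline\omega$ is canonically trivial on it, so forms become functions, and we let $\|\cdot\|$ be their supremum norm. We use the following standard facts (see \cite[Ch.~8]{Hid} and \cite{Lan}).

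\begin{itemize}
\item[(I1)] The group $\mathcal J=G(\A_{F,f}^p)\times Q(\cO_F\otimes\Z_p)$ acts by isometries. It is transitive on the cusps of the Igusa tower, since its first factor is transitive on the cusps of level prime to $p$ and its second factor maps onto the covering group. The value of a form at the $g$-translate of the standard cusp is its constant term at $g$, times a unit and a fixed period.
\item[(I2)] For $h\in H(\A^p_{F,f})$, the Fourier coefficients of the restriction of a form to $\{h\}\times\mathrm U(\sV_1)$ are bounded by a fixed multiple of its norm. Indeed, they are the coefficients of its value on the product of a CM abelian variety and a Tate object.
\item[(I3)] Suppose that $g\in Q(F_p)$ is some $t_a$ or is central. Then its action on functions corresponds to $\det(g|\sV^\circ)^kg$ in weight $k$ or $(k,\ad)$.
\end{itemize}

For $v\in S_F$, $a\in\cO_v^\times$ and a uniformiser $\varpi$, define
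\[
\langle a\rangle=t_a,\qquad U_v=(Nv)^{-2}\sum_{u\in\mathsf N(\cO_v/v)}ut_\varpi.
\]
If $v\mid p$, take $\varpi=p$, and multiply these operators by $a^{k-1}$ and $p^{k-1}$ respectively. By (I3), their action on functions is independent of the weight. They have norm at most one. For $U_v$ with $v\mid p$, this holds because $U_v$ is $p^{-3}$ times the trace of a map raising three Serre--Tate coordinates to the $p$th power.

By (I3) again, a central character occurring in weight $k$ or $(k,\ad)$ has valuation $2k$ at $p\in L_w^\times$. This valuation depends only on the infinity type, which in weight one is that of $\chi^2$. So $\ord_p\chi_w(p)=1$, and $\chi_w=\chi_p$ if $\chi$ comes from $K_1$. For such $\chi$, the $\varepsilon$-factor in Lemma~\ref{square} at $\ell\mid n$ is $\varepsilon(\frac12,\chi_\ell)^2=1$, since $\chi_\ell$ is trivial on $\Q_\ell^\times$. Moreover $L(\frac12,\pi_L\otimes\chi)=L(A/K_1,\chi,1)L(A'/K_1,\chi,1)$. Proposition~\ref{bdp}(ii) therefore gives
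\begin{equation}\label{factor}
b(\chi)^2\doteq\sL_{A,n}(\hat\chi)^2\,\sL_{A',n}(\hat\chi)^2\qquad\text{for very ramified characters $\chi$ of $K_1$.}
\end{equation}

\begin{lemma}\label{cusp}
Let $\Theta$ be a form of weight one with $\|\Theta\|\le1$, whose values at all Igusa cusps are divisible by $p^m$. Let $\mathbf e$ be a basis vector of $\mathcal A$ in its canonical trivialisation. After increasing the level at $p$, there are cusp forms of weight $(k,\ad)$, with $k$ arbitrarily large, that are congruent to $\Theta\mathbf e$ modulo $p^m$ on the Igusa locus.
\end{lemma}

\begin{proof}
Let $I$ be the Igusa cover of level $p^s$, with $s\ge m$ large. It is finite \'etale over the ordinary locus of a smooth toroidal compactification \cite{Lan}. Let $D$ be its boundary. Then $\Theta\mathbf e$ is a section of $\mathcal A(-D)/p^m$ on $I$.

The higher direct images of subcanonical automorphic bundles on the minimal compactification vanish, also in characteristic $p$ \cite{LS}, and the ordinary locus there is affine. The direct image of $\cO_I/p$ is filtered by automorphic bundles, because the irreducible mod $p$ representations of the covering group are algebraic. Hence $\rH^1(I,\mathcal A(-D)/p)=0$, and our section lifts to the formal scheme $I$.

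The generic fibre of $I$ is open and closed in the ordinary locus of the variety with level $p^s$. Extend the lift by zero. We obtain a section of the coherent sheaf of cusp forms on the affinoid $|\mathrm{Ha}|=1$ of the minimal compactification. Here $\mathrm{Ha}$ is a lift of a power of the Hasse invariant, chosen to be $1$ modulo $p^m$ as a function. Since $\det\underline\omega$ is ample, such a section is a limit of global cusp forms divided by powers of $\mathrm{Ha}$.
\end{proof}

\subsection{The theta family}

Fix $f\in\pi$, spherical outside $S_F$. For $v\in S_F$, fix a locally constant function $\phi'_v$ on $\GL_2(\cO_v)\times\cO_v^2$, extended by zero. For $v\mid n$, let $\phi'_v$ be the characteristic function of this set. At all these places put
\[
\phi_{\chi,v}(x)=\chi_w(\det x')^{-1}\phi'_v(x',x_3)1_{\cO_v^2}(x_4),
\]
and use the spherical vector elsewhere. Let $\Theta_\chi$ be the theta lift of $f\chi$ to $G$ with these data. It has a level of the kind described above. For $v\in S_F$ we have
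\begin{equation}\label{Uv}
\langle a\rangle\Theta_\chi=\Theta_\chi,\qquad U_v\Theta_\chi=\Theta_\chi.
\end{equation}
Indeed, $t_\varpi$ replaces $1_{\cO_v^2}$ by $Nv\cdot1_{\varpi\cO_v^2}$. The first three rows of $x$ have rank two modulo $v$, so summing over $\mathsf N(\cO_v/v)$ covers each class of $x_4$ exactly $Nv$ times.

\begin{lemma}\label{measure}
The forms $\Theta_\chi$ are holomorphic of weight one, and $\chi\mapsto\Theta_\chi$ is a measure.
\end{lemma}

\begin{proof}
Let $\sW_0$ be $K_1$ with its norm form, a positive definite quadratic plane over $\Q$ that is unimodular at $p$. Its discriminant is a norm from $L$, so $\sW\simeq\sW_0\otimes L$, and the isometry can be chosen integral at $p$. The theta kernel at $h=1$ is then the restriction to $G$ of a Siegel theta series of $\sW_0$, of genus eight and weight one.

At $p$, use the Schr\"odinger model on $(\sV_p/\Q_p\sV^\circ)\otimes\sW_0$. It is obtained by a Fourier transform in $x_4$, which preserves $1_{\cO_v^2}$. At $v\mid n$, changes of model have only powers of $\ell$ in their denominators. The Fourier coefficients of the Siegel theta series are sums of values of the Schwartz function. The Siegel Igusa tower is irreducible \cite[V.7]{FC}, so the $q$-expansion principle bounds the norm of the kernel by a fixed multiple of the supremum of this function.

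The integrand defining $\Theta_\chi$ is invariant under an open compact subgroup of $H(\A_{F,f})$ that is independent of $n$ and $\chi$. The integral is thus a fixed finite sum, over representatives $h_j$ that may be taken trivial at $p$ and $n$. Finally, each value of $\chi(h_j)\omega(1,h_j)\phi_\chi$ is a bounded multiple of a Dirac measure in $\chi$.
\end{proof}

\begin{lemma}\label{constant}
Suppose that no $z_\ell$ is zero and that $\sL_{A,n}(\psi_z)\to0$. Then the values of $\Theta(\psi_z)$ at the Igusa cusps tend to $0$ uniformly.
\end{lemma}

\begin{proof}
Since $\sW$ is anisotropic, the constant term $c_g(\chi)$ at $g\in\mathcal J$ is $\theta^0_{\phi^0}(f\chi)(1)$, where at split places
\[
\phi^0_v(x')=\int\omega(g_v)\phi_{\chi,v}(x',0,x_4)\,dx_4.
\]
We claim that $c_g(\chi)=b(\chi)e_g(\hat\chi)$ for very ramified $\chi$, where $e_g$ is a measure whose norm is also bounded in $g$. Away from $p$, the stabiliser of $Le_4$ only multiplies the constant term by a unit and moves the point of $H$ at which it is evaluated. By the Iwasawa decomposition we may therefore suppose that $g$ lies in the maximal compact subgroup. We examine the factors of \eqref{binary}.
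\begin{itemize}
\item At $v\in S_F$ prime to $p$, only finitely many $\phi^0_v$ occur, and $Z_v(\phi^0_v)$ is a Laurent polynomial in $\chi_w(\varpi)$.
\item At $v\mid p$, the element $g_v^{-1}$ acts on the first three rows through $\GL_3(\Z_p)$. If $a$ is its top left $2\times2$ block, then $\phi^0_v$ is $\chi_w(\det ax')^{-1}$ times one of finitely many functions supported on $\GL_2(\Z_p)$. The local $L$-factor is $1$.
\item At $v\mid n$, the function $\phi^0_v$ factors through $M_2(\cO_v/v)$ and transforms on the right by the non-trivial character $\chi_w^{-1}\circ\det$. It thus vanishes on singular matrices. So $Z_v$ acts on the spherical vector by $\phi^0_v(1)$, which is a $\Z[1/\ell]$-linear combination of values of $\chi_w$.
\end{itemize}
This proves the claim. By \eqref{factor}, we get $c_g^2\doteq e_g^2\sL_{A,n}^2\sL_{A',n}^2$ at the very ramified characters of $K_1$. A measure on $\cG_n$ that vanishes at all of these is killed by $\prod_{\ell\mid n}(\sigma_\ell-1)$. Multiply by this element, evaluate at $\psi_z$, and apply (I1).
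\end{proof}

\begin{lemma}\label{nonzero}
The data $f$ and $\phi'_v$ can be chosen so that $\|\Theta(\psi_z)\|$ does not tend to $0$ when $z$ is sufficiently small.
\end{lemma}

\begin{proof}
Put
\[
b_n(\chi)=b(\chi)\prod_{v\in S_F\cup n}L(\tfrac12,\pi_v\chi_w)^{-1}.
\]
For a small normal open subgroup $\mathcal U_v\subset\GL_2(\cO_v)$, let $\delta_v$ be its characteristic function divided by its volume. If $\phi'_v=\delta_v(x')$, the constant term at the standard cusp is $b_n(\chi)f(1)$. So $b_n$ is a measure, by Lemma~\ref{measure}. By \eqref{factor} and Proposition~\ref{bdp}(iii), the image of $b_1$ on $\Gamma$ is non-zero.

Let $v_1,v_2$ be the primes of $F$ above $p$, and let $\Gamma_j$ be the $\Z_p$-quotient of $\Gamma$ unramified outside $v_j$. The pair $(\pi_F,L)$ has sign $+1$ and is not dihedral. By \cite[Thm.~1.4]{CV} and Galois conjugation, $L(\frac12,\pi_L\otimes\mu_j)\ne0$ for all but finitely many characters $\mu_j$ of $\Gamma_j$ of finite order. Since $\Gamma$ embeds in $\Gamma_1\times\Gamma_2$ and $\tau^2\ne1$, we can choose such characters so that $\mu=\mu_1\mu_2$ satisfies
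\[
b_1(\mu)\ne0,\qquad\mu(\tau^2)\ne1.
\]
At $\mu$, the inverse Euler factor at $\ell\mid n$ tends to $(1-\mu(\tau^2)^{\pm1})^2$. So $b_n(\mu)$ does not tend to $0$, and neither does $b_n(\mu\psi_z)$ for small $z$.

Let $\sT\subset H$ be the stabiliser of $y_0=(1,0)\in\sW$. It maps isomorphically to the torus $L^\times/F^\times$ of the adjoint group. By Waldspurger's formula, the periods against $\mu_1^{-1}$ and $\mu_2^{-1}$ are non-zero on the vectors of $\pi$ that are spherical outside $S_F$. For such vectors consider
\[
J(f,f')=\int_{[\sT]}f(t)f'(t)\mu^{-1}(t)\,dt.
\]
This is a sum of products of two periods, indexed by the factorisations of $\mu$. By the choice of $S_F$, the terms transform by distinct characters of $\sT(F_{S_F})^2$. Hence $J(f,f')\ne0$ for some $f,f'$. Translating both by an element of $\sT(F_{S_F})$, we may make them invariant under any given compact group of lower unipotent matrices.

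Now take
\[
\phi'_v(x',x_3)=\mu_w(\det x')^{-1}\delta_v(x')1_{(1,0)\mathcal U_v}(x_3).
\]
Then $\phi_\chi=\phi^0\otimes\phi^1$ for the decomposition $\sV=\sV_0\oplus\sV_1$, and $\phi^1$ is independent of $n$ and $\chi$. Restrict $\Theta_\chi$ to $H\times\mathrm U(\sV_1)$, take the Fourier coefficient of index one, and integrate over $[H]$ against $f'\cdot(\chi\mu)^{-1}$. By the transpose of \eqref{binary}, the result is
\[
b_n(\chi\mu)\int_{\sT(\A_{F,f})\backslash H(\A_{F,f})}\phi^1(h^{-1}y_0)\,\mu^{-1}(h)\,J(hf,hf')\,dh,
\]
where $\phi^1$ is written in the Schr\"odinger model on $\sW$. Modulo $\sT$, the integrand is supported in the hyperspecial subgroup at $v\notin S_F$. At $v\in S_F$ it is supported in the product of a fixed compact lower unipotent group with $\mathcal U_v$. The integral is therefore a non-zero multiple of $J(f,f')$.

The integration over $[H]$ is a fixed finite sum whose coefficients are multiples of Dirac measures in $\chi$. Evaluate at $\psi_z$ and apply (I2). This bounds $|b_n(\mu\psi_z)|$ by a fixed multiple of $\max\{\|\Theta(\psi_z)\|,p^{-m}\}$.
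\end{proof}

\subsection{Galois representations}

Let $\Pi$ be generated by a cuspidal eigenform of weight $(k,\ad)$, with $k$ large and level as above. Its real components are discrete series of regular highest weight. By \cite[Cor.~5.3]{Lab}, it has a base change to $\GL_4/L$ which is an isobaric sum of conjugate self-dual cuspidal representations, compatibly at the split and the unramified places. By \cite{ChH,Car}, there is then a semisimple representation $\rho_\Pi:G_L\to\GL_4(\overline\Q_p)$ with these properties:
\begin{itemize}
\item $\rho_\Pi^c\simeq\rho_\Pi^\vee\otimes\epsilon$, and $\rho_\Pi$ is pure of weight $-1$ and de Rham with distinct Hodge--Tate weights;
\item $\rho_\Pi$ is unramified outside $S_F\cup n$;
\item at a split place, $\Pi_w$ is tempered, and $\Pi_w\otimes|\cdot|^{1/2}$ corresponds to the Frobenius-semisimplified Weil--Deligne representation of $\rho_\Pi|_{G_{L_w}}$.
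\end{itemize}
Here $|\cdot|$ corresponds to $\epsilon$, which has Hodge--Tate weight $1$. At the chosen $w\mid p$, the Hodge--Tate weights are $k-1$, $3-k$, $1-k$ and $-1-k$. The valuation of the central character, computed above, shows that these occur at $w$ and not at $\bar w$.

\begin{lemma}\label{local}
\textup{(i)} Let $v\in S_F$. Suppose that the $\langle a\rangle$ and $U_v$ have a common eigenvector in $\Pi$ with unit eigenvalues, defining a character $\gamma_w$ of $L_w^\times$. Then $\rho_\Pi|_{G_{L_w}}$ has a subrepresentation $\gamma_w$.

\textup{(ii)} If $\sigma$ is the image of an inertia element at a prime above $n$, then
\[
(\tr\sigma-4)(\sigma-1)(2\sigma+2-\tr\sigma)=0.
\]
\end{lemma}

\begin{proof}
(i) The eigenvector survives in the Jacquet module for $Q$. The factor $\GL_1$ acts on it, in the normalised Jacquet module, by a character $\beta$. By the definition of the operators, $\gamma_w(a)=\beta(a)|a|^{1/2}$ if $v\nmid p$, and $\gamma_w(a)=\beta(a)|a|^{1/2}a^{k-1}$ if $v\mid p$. Since $\Pi_w$ is tempered, $\beta$ is the top of one of its segments. So $\beta|\cdot|^{1/2}$ occurs in the kernel of the monodromy operator, which proves the claim for $v\nmid p$. For $v\mid p$, the slope of this line equals the lowest jump $1-k$ of the Hodge filtration. The line is therefore weakly admissible, and it gives the subrepresentation $\gamma_w$.

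(ii) The representation $\Pi_w$ has a vector on which the parahoric subgroup of type $(2,2)$ acts by a tame character $\beta$ of the determinant of the first block. If $\beta=1$, then $\sigma$ is unipotent. Otherwise $\Pi_w=(\pi_1\otimes\tilde\beta)\times\pi_2$, where $\tilde\beta$ extends $\beta$ and the $\pi_j$ have Iwahori-fixed vectors. The parahoric eigenvector forces both $\pi_j$ to be spherical. Then $\sigma$ is semisimple with eigenvalues $1,1,d,d$ for some $d$. The identity holds in both cases, and also at $\bar w$ by duality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{converse}]
Suppose that $\sL_{A,n}(\psi_z)\to0$.

\emph{Step 1: the congruence.} By Lemmas~\ref{cusp}, \ref{constant} and \ref{nonzero}, a fixed multiple of $\Theta(\psi_z)\mathbf e$ is congruent modulo $p^m$ to a cusp form whose norm is bounded below. Consider the $\cO$-algebra acting on these cusp forms that is generated by the spherical Hecke operators at the split places outside $S_F\cup n$, and by the $\langle a\rangle$ and $U_v$. The congruence defines a homomorphism $\lambda_i$ from this algebra to $\cO/p^m$. By \eqref{Uv}, it sends $\langle a\rangle$ and $U_v$ to $1$.

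Localise at the corresponding maximal ideal. The $U_v$ are then invertible, so the forms embed in Jacquet modules, which have length at most $24$ at each place. The nilradical thus has bounded exponent. After decreasing $m$, the map $\lambda_i$ factors through the reduced quotient $\T_i$.

Let $R_i$ be the $\T_i$-algebra generated by the product of the $\rho_\Pi$, taken over the points of $\T_i$. Let $\T$ and $R$ be the ultraproducts, and let $\lambda:\T\to\Phi$ be the limit of the $\lambda_i$. By Lemma~\ref{gens}, $R$ is a finite $\T$-module. So $\bar R=R\otimes_\T\Phi$ is a finite-dimensional Cayley--Hamilton algebra, and its finite-dimensional modules are admissible representations of $\bG_L$. By the unramified theta correspondence and the \v Cebotarev theorem, its determinant is that of
\[
V'\oplus\mathbf 1\oplus\epsilon,\qquad V'=V_A\otimes\psi_z^{\pm1}.
\]
The sign will play no role. The simple $\bar R$-modules are these three summands. The module $\mathbf 1$ has no non-split self-extension, because it occurs with multiplicity one \cite[\S1.4]{BC}.

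\emph{Step 2: local splittings.} Let $v\in S_F$. Let $\mathfrak a\subset R$ be the left ideal generated by the elements $g-\gamma_w(g)$, with $g$ in the decomposition group at $w$. We have $\lambda\circ\gamma_w=1$. For small $z$, neither $V'$ nor $\epsilon$ has invariants at $w$. So some $a\in\mathfrak a$ acts invertibly on $V'$ and on $\epsilon$, and it acts by zero on $\mathbf 1$.

Let $u\in R$ be the adjugate of $a$, which is a polynomial in $a$ over $\T$. It acts on $\mathbf 1$ by a non-zero scalar. In each $\rho_\Pi$, the ideal $\mathfrak a$ kills the line of Lemma~\ref{local}(i). Hence $u$ is either zero there or has that line as its image, and so $\mathfrak au=0$. Consequently, if $Y\to\mathbf 1$ is a surjection of $\bar R$-modules, then $uY$ provides a splitting at $w$.

At $\bar w$, each $\rho_\Pi$ has the dual one-dimensional quotient. The transposed argument shows that any injection $\epsilon\to Y$ of $\bar R$-modules splits at $\bar w$.

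\emph{Step 3: the module $\mathbf 1$ is projective.} Let $0\to X\to Y\to\mathbf 1\to0$ be an exact sequence of $\bar R$-modules with $X$ simple. We show that it splits. The case $X=\mathbf 1$ was noted above.

If $X=V'$, its class lies in $\rH^1_n(K_1,V')\oplus\rH^1_n(K_1,V'\otimes\eta_2)$. By Step 2 it is trivial at one prime of $K_1$ above $p$. It is transverse at $n$ because no $z_\ell$ is zero. So it vanishes, by Lemma~\ref{near}(a).

If $X=\epsilon$, then inertia above $n$ acts unipotently on $Y$, whereas $\lambda(\tr\sigma_\ell)=2+2\psi_z(\sigma_\ell)^{\pm1}\ne4$. By Lemma~\ref{local}(ii), $Y$ is unramified above $n$. By Step 2 it splits at all primes above $S_F$, and it is unramified elsewhere. Its class therefore lies in $\cO_L^\times\otimes\Phi$ and is trivial above $p$. This space is spanned by the fundamental unit of $F$, whose $p$-adic logarithm is non-zero. So the class vanishes.

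\emph{Step 4: the contradiction.} Take $u$ as in Step 2. The module $Ru\otimes_\T\Phi$ is generated by one vector invariant at $w$, so its maximal semisimple quotient is $\mathbf 1$ or zero. By Step 3 it has dimension at most one. Nakayama's lemma gives $d\in\T$ with $\lambda(d)\ne0$ and $dRu\subset\T u$.

Thus, in every $\rho_\Pi$ in which $du\neq0$, the image of $u$ is a $G_L$-stable line. Let $\beta$ be its character. By purity, the constituent $\epsilon/\beta^c$ of $\rho_\Pi$ has the same Hodge--Tate weights as $\beta$. As the weights of $\rho_\Pi$ are distinct, $\beta\beta^c=\epsilon$. Hence
\[
d\,(gg^c-\epsilon(g))\,u=0\quad\text{in $R$, for all }g\in G_L.
\]
Acting on $\mathbf 1$ gives $\epsilon(g)=1$ for all $g\in G_L$, which is false.
\end{proof}

\section{Proof of Theorem A}

\subsection{Non-vanishing over the auxiliary field}

Evaluating $\sL_{A,n}$ at $\psi_z$ gives a sequence of power series in $z$ over $\widehat{\Q_p^{\rm ur}}$, converging uniformly on a small polydisc. By Proposition~\ref{bdp}(i), Frobenius multiplies them by $\psi_z(\Fr_{\mathfrak p})^{-1}$ modulo $p^m$. Choose $\xi\in\widehat{\Z_p^{\rm ur}}$ with $\Fr(\xi)=\xi+1$. Then
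\[
\sL_n(z)=\lim\psi_z(\Fr_{\mathfrak p})^\xi\sL_{A,n}(\psi_z)
\]
exists, and it is an analytic function near the origin with coefficients in $\Q_p$. The trace of $P_A[n]$ to $K_1[n/\ell]$ is $a_\ell(A)P_A[n/\ell]$, so $\sL_n$ vanishes on each hyperplane $z_\ell=0$.

Write $n=n'n''$, and let $z$ be small and supported on $n'$. The element
\[
P(n'',z)=\sum_s sD_{n''}P_A[n]\otimes\psi_z(s),
\]
where $s$ runs over representatives of $\Gal(K_1[n']/K_1)$, is Galois invariant in $A(K_1[n])\otimes(\cO/p^m)(\psi_z)$. The groups $A(K_1[n])[p^\infty]$ are bounded, since $A[p^\infty]$ is unramified at $n$. So its Kummer class descends to a class $\kappa(n'',z)\in\rH^1_n(K_1,V_A\otimes\psi_z)$. These classes have the following properties.

\begin{itemize}
\item[(K1)] The class $\kappa(n'',z)$ is transverse at each $\ell\mid n''$. Indeed, $D_\ell$ acts on reductions modulo $\ell$ as multiplication by $\ell(\ell+1)/2$.
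\item[(K2)] We have $\kappa(\ell,z)(\sigma_\ell)=\pm\tau\,\kappa(1,z)(\Fr_\ell^2)$. This is Kolyvagin's relation \cite[Prop.~6.2]{Gro}. Its proof applies to each conjugate $s$ and to every $p$. By the norm and congruence relations, the left side is, up to sign, the reduction of $P(1,z)$ multiplied by $p^{-m}(a_\ell(A)-(\ell+1)\Fr)$. The Kummer map on $A(\F_{\ell^2})$ is multiplication by $p^{-m}(a_\ell(A)\Fr-(\ell+1))$.
\item[(K3)] We have $\loc_{\mathfrak p}\kappa(n'',z)=0$ if and only if $\bigl(\prod_{\ell\mid n''}\partial/\partial z_\ell\bigr)\sL_n$ vanishes at $z$.
\end{itemize}
For (K3), the derivative is $h^{\nu(n'')}\Log_AP(n'',z)$ up to a unit, by the norm relation. It vanishes if the local class does, because $\Log_A$ is bounded. Conversely, if it vanishes, then a fixed multiple of $\mathcal E(\Fr)P(n'',z)$ is divisible by $p^m$ in the formal group. Here $\mathcal E(\Fr)$ acts by a scalar close to $\mathcal E(1)\ne0$. Restriction to the completion of $K_1[n]$, a cyclic extension, has kernel of order at most $\#\rH^0(\Q_p,A[p^m]\otimes\psi_z)$, which is bounded. So the local class vanishes.

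\begin{thm}\label{split}
If $\nu(n)>r_0$, then $\kappa(n,0)\ne0$.
\end{thm}

\begin{proof}
Write $\sL_n=\sL^*\prod_{\ell\mid n}z_\ell$. We first show that no $z_\ell$ divides $\sL^*$. Take a small $z$ whose only zero coordinate is $z_\ell$. Theorem~\ref{converse} for $n/\ell$ and (K3) give $\kappa(1,z)\ne0$. By Lemma~\ref{near}(b), this class is not transverse at $\ell$. So $\kappa(\ell,z)\ne0$, by (K2). By (K1) and Lemma~\ref{near}(a), it is non-zero at $\mathfrak p$. Hence $\partial\sL_n/\partial z_\ell$ is non-zero at $z$, as required.

Suppose that $\sL^*(0)=0$. Since $\sL^*$ is coprime to $\prod z_\ell$, the Weierstrass preparation theorem gives zeros of $\sL^*$ that are arbitrarily small, have no zero coordinate, and have bounded degree over $\Q_p$. They all lie in one finite extension $\Phi$. This contradicts Theorem~\ref{converse}. So $\sL^*(0)\ne0$, and (K3) gives the result.
\end{proof}

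\subsection{Derived points as toric periods}\label{ss:periods}

Fix $r>r_0$ as in Proposition~\ref{adj}, and put $n=\ell_1\cdots\ell_r$, $\ell'=\ell_{r+1}$ and $s=-w_E(-1)^r$.

Let $\mathcal B$ be the quaternion algebra over $\Q$ ramified at $\ell'$ and $\infty$, and let $\mathcal R$ be an Eichler order of level $N$. The supersingular points of $X_0(N)$ modulo $\ell'$ are rational over $\F_{\ell'^2}$ and form the set $\mathcal B^\times\backslash\widehat{\mathcal B}^\times/\widehat{\mathcal R}^\times$. Frobenius acts on them as a uniformiser of $\mathcal B_{\ell'}$.

Fix a non-zero functional $\beta_0:T_pE\to\Z_p$ with $\beta_0\tau=s\beta_0$. Composing it with the Kummer map $E(\F_{\ell'^2})\to E[p^m]$ gives $\beta:E(\F_{\ell'^2})\to\Z/p^m$. Then $f_0=\beta\circ\varphi$ is a function on the supersingular points. Its Hecke eigenvalues are the $a_q$, and its Frobenius eigenvalue is $s$.

\subsubsection*{Cuspidal types}
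For $\ell\mid n$, let $\bar C_\ell$ be the module of functions $\mathbb P^1(\F_\ell)\to\Z/p^m$ with sum zero, modulo the constants. It is free of rank $\ell-1$, and it is a representation of $\mathrm{PGL}_2(\F_\ell)$. Fix a non-split torus $\sT_\ell=\langle\sigma\rangle$, which acts simply transitively on $\mathbb P^1(\F_\ell)$. The Kolyvagin derivative
\[
\bar D_\ell(\phi)=\sum_jj\,\phi(\sigma^j\infty)
\]
is a surjective $\sT_\ell$-invariant functional on $\bar C_\ell$.

Let $\vartheta$ run over the characters of $\sT_\ell$ of $p$-power order with $\vartheta^2\ne1$, up to inversion. Put
\[
\Lambda_\ell=\Z_p[u_\ell]\big/\prod_\vartheta\bigl(u_\ell+2-\vartheta(\sigma)-\vartheta(\sigma)^{-1}\bigr).
\]
The defining polynomial is a product of an unbounded number of distinguished polynomials. So we may assume that it lies in $(p^m,u_\ell^2)$.

\begin{lemma}\label{types}
There is a representation $C_\ell$ of $\mathrm{PGL}_2(\F_\ell)$, free over $\Lambda_\ell$, whose specialisation at $\vartheta$ is the cuspidal representation attached to $\vartheta$, and such that $C_\ell/(p^m,u_\ell)\simeq\bar C_\ell$. The functional $\bar D_\ell$ lifts to a $\sT_\ell$-invariant functional $C_\ell\to\Lambda_\ell$.
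\end{lemma}

\begin{proof}
On the identity and on the unipotent, split and elliptic classes, the cuspidal character has values $\ell-1$, $-1$, $0$ and $-\vartheta(t)-\vartheta(t)^{-1}$. These lie in $\Lambda_\ell$, and they reduce to the character of $\bar C_\ell$. All these representations are absolutely irreducible modulo $p$, already on the Borel subgroup. By Carayol's theorems \cite{Cy}, such representations descend to the ring of their traces and are determined by their traces. This gives $C_\ell$ and the isomorphism.

The module $\bar C_\ell$ is cyclic under $\sT_\ell$, hence so is $C_\ell$. Thus $C_\ell\simeq\Lambda_\ell[X]/(P)$, where $P$ is the characteristic polynomial of $\sigma$. Every cuspidal representation has a $\sT_\ell$-fixed vector, so $P(1)=0$. The coinvariants are therefore free of rank one, and $\bar D_\ell$ lifts.
\end{proof}

Put $\Lambda=\bigotimes_\ell\Lambda_\ell$ and $C=\bigotimes_\ell C_\ell$, and let $D:C\to\Lambda$ be the product of the lifted functionals. The group $\widehat\Q^\times\widehat{\mathcal R}^\times\mathcal B_{\ell'}^\times$ acts on $C$, through $\mathrm{PGL}_2(\F_\ell)$ at $\ell\mid n$ and through the unramified character of sign $s$ at $\ell'$. For a $\Lambda$-algebra $\Lambda'$, a \emph{form over $\Lambda'$} is an equivariant function $\mathcal B^\times\backslash\widehat{\mathcal B}^\times\to C\otimes_\Lambda\Lambda'$.

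The $\ell$-neighbours of $g\in\widehat{\mathcal B}^\times$ are indexed by $\mathbb P^1(\F_\ell)$, and the values of $f_0$ on them have sum $a_\ell f_0(g)=0$. So the values of $f_0$ at the simultaneous neighbours of $g$, for all $\ell\mid n$, define an element $f_n(g)\in\bigotimes_\ell\bar C_\ell$. The function $f_n$ is a form over $\Z/p^m$, with Hecke eigenvalues $a_q$ for $q\nmid Nn\ell'$.

\subsubsection*{Four periods}
Let $(k,\eta)$ be one of the pairs
\[
(K,1),\qquad(K,\eta_1),\qquad(K_1,1),\qquad(K_1,\eta_K),
\]
and let $d$ be the conductor of $\eta$. Then $\eta\circ N_{k/\Q}$ is a primitive ring class character of conductor $d$. It is trivial locally at every prime dividing $Nn\ell'$.

Reduce a Heegner point for $k$ of conductor $d$ modulo $\ell'$. This gives an embedding $k\subset\mathcal B$ and an element $g_{k,\eta}\in\widehat{\mathcal B}^\times$. Under reduction, the Galois action becomes left multiplication by $\widehat k^\times$, and isogenies become right multiplication. We choose $g_{k,\eta}$ so that it conjugates $k^\times$ into the diagonal torus at the primes dividing $N$, and into a fixed unramified torus at the primes dividing $n\ell'$, lifting $\sT_\ell$ if $\ell\mid n$. For a form $f$, put
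\[
\cP_{k,\eta}(f)=\sum_{t\in\Pic(\cO_{k,d})}\eta(Nt)\,D(f(tg_{k,\eta})).
\]
By the definition of $\bar D_\ell$, up to a unit we have
\begin{equation}\label{period}
\cP_{K,1}(f_n)=\beta(P_n\bmod\ell').
\end{equation}

\begin{lemma}\label{two}
Neither $\cP_{K_1,1}(f_n)$ nor $\cP_{K_1,\eta_K}(f_n)$ tends to $0$.
\end{lemma}

\begin{proof}
The map $z\mapsto\sum_{a\bmod D_K}\eta_K(a)\varphi(z+a/D_K)$ is a modular parametrisation of $E^K$. Its Heegner point of conductor $n$ for $K_1$ is the $\eta_K$-weighted trace of a Heegner point of $E$ of conductor $D_Kn$. So, as in \eqref{period}, the two periods tend up to units to $\beta_0(\kappa(n,0)(\Fr_{\ell'}^2))$, for $A=E$ and $A=E^K$ respectively.

Complex conjugation acts on $\kappa(n,0)$ by $-w_A(-1)^r$ \cite[Props.~5.3--5.4]{Gro}. Together with (K1), this shows that in both cases the class lies in $\Rel(V\otimes\eta,n)$ for some $\eta\in\langle\eta_K,\eta_1\rangle$ with $\eta(\tau)=\eta(-1)=s$. By Theorem~\ref{split} it spans this line. By (gen), its value at $\Fr_{\ell'}^2$ is a non-zero vector of the $s$-eigenspace of $\tau$, on which $\beta_0$ is injective.
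\end{proof}

\begin{prop}\label{wald}
There is a constant $C_0\in\C^\times$, independent of $i$, such that every Hecke eigenform $f$ over $\C$, for any homomorphism $\Lambda\to\C$, satisfies
\[
\cP_{K,1}(f)^2\,\cP_{K,\eta_1}(f)^2=C_0\,\cP_{K_1,1}(f)^2\,\cP_{K_1,\eta_K}(f)^2.
\]
\end{prop}

\begin{proof}
The function $D\circ f$ lies in an infinite-dimensional automorphic representation $\Pi$ of $\mathcal B^\times/\Q^\times$. It is spherical outside $Nn\ell'$. The vectors of $\Pi$ of its level are spanned by real-valued functions, so it suffices to prove the identity for those. Waldspurger's formula \cite{Wal} gives
\[
\cP_{k,\eta}^2=C_{k,\eta}\,\frac{L(\frac12,\Pi_k\otimes\eta)}{L(1,\Pi,\ad)}\,\mathcal Q.
\]
Here $\mathcal Q$ is the product of the normalised local integrals at the primes dividing $Nn\ell'$. It is the same for all four pairs, because the local tori and characters are the same. At the other places we use the Gross--Prasad test vector of an unramified representation, whose normalised local integral does not depend on the representation \cite[\S3]{CST}. So $C_{k,\eta}$ is a non-zero constant depending only on $(k,\eta)$. Finally,
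\[
L(\tfrac12,\Pi_K)L(\tfrac12,\Pi_K\otimes\eta_1)=L(\tfrac12,\Pi_{KK_1})=L(\tfrac12,\Pi_{K_1})L(\tfrac12,\Pi_{K_1}\otimes\eta_K).\qedhere
\]
\end{proof}

\subsection{A lifting lemma}

The form $f_n$ need not be the reduction of an eigenform of characteristic zero. The next lemma will lift a bounded multiple of it to an eigenform with coefficients in the Hecke algebra.

\begin{lemma}\label{lift}
Let $\Lambda=\Z_p[u_1,\dots,u_r]/J$ with $J\subset(p^m)+(u)^2$. Let $\T$ be a finite $\Lambda$-algebra and $\bM$ a finite $\T$-module. Suppose that multiplication by an integer $e$ on $\bM$ factors $\Lambda$-linearly through a free $\Lambda$-module. Let $\lambda:\T\to\Z/p^m$ be a homomorphism killing the $u_j$, and let $\alpha:\bM\to\Z/p^m$ be $\lambda$-linear. Let $d$ generate the $r$th Fitting ideal of $\Omega_{\T/\Z_p}\otimes_\lambda\Z/p^m$. Then there is a $\T$-linear map $\tilde\alpha:\bM\to\T$ with
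\[
\lambda\circ\tilde\alpha=e^{r+1}d\,\alpha.
\]
\end{lemma}

\begin{proof}
Write $\T=\Z_p[X_1,\dots,X_g]/I$ with $g\ge r$. Let $F_1,\dots,F_r$ lift the $u_j$. The ideals of $\Z/p^m$ are totally ordered, so up to a unit $d$ is a maximal minor of the Jacobian matrix at $\lambda$ of some $F_{r+1},\dots,F_g\in I$. Write
\[
F_j(X)-F_j(Y)=\sum_kw_{jk}(X,Y)(X_k-Y_k),\qquad\det(w_{jk})=\sum_ta_t\otimes b_t\in\T\otimes_{\Z_p}\T.
\]
The left sides of the first equations vanish in $\T\otimes_\Lambda\T$. By Cramer's rule, the determinant is killed there by all $X_k-Y_k$. So for any $\Lambda$-linear $\xi:\bM\to\Lambda$, the map
\[
\tilde\xi(x)=\sum_t\xi(a_tx)b_t
\]
is $\T$-linear. Moreover $\lambda\tilde\xi(x)=\lambda\xi(\Delta x)$, where $\Delta=\sum_t\lambda(b_t)a_t\in\T/p^m$.

Put $\bar\bM=\bM/p^m$. Every functional on $\bar\bM/(u)\bar\bM$, multiplied by $e$, lifts to some $\xi$. Since $\Z/p^m$ is self-injective, it is enough to prove that
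\begin{equation}\label{koszul}
x\in\bar\bM,\quad\Delta x\in(u)\bar\bM\quad\Longrightarrow\quad e^rd\,\alpha(x)=0.
\end{equation}

A relation $\sum u_jy_j=0$ in a free $\Lambda/p^m$-module forces each $y_j$ into $(u)$ times that module, by the hypothesis on $J$. In $\bar\bM$, such a relation therefore forces $ey_j\in(u)\bar\bM$.

Let $(\mathcal K,\partial)$ be the Koszul complex of $\bar\bM$ for the elements $X_k-\lambda(X_k)$. Let $w_j$ be the $j$th row of $(w_{jk}(X,\lambda(X)))$. Then $\partial w_j=u_j$ for $j\le r$, and $\partial w_j=0$ for $j>r$. We claim that
\[
e^j\,w_{j+1}\wedge\dots\wedge w_g\otimes x\in\partial\mathcal K+(u)\mathcal K\qquad(0\le j\le r).
\]
For $j=0$ this is the hypothesis of \eqref{koszul}. Suppose that $j<r$ and that the element equals $\partial y+\sum u_ky_k$. Applying $\partial$ gives a relation among the $u_k$ in which the coefficient of $u_{j+1}$ is
\[
e^jw_{j+2}\wedge\dots\wedge w_g\otimes x-\partial y_{j+1}.
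\]
Its multiple by $e$ lies in $(u)\mathcal K$, which is the claim for $j+1$.

Take $j=r$ and apply $\alpha$ to each coordinate. This kills $\partial\mathcal K+(u)\mathcal K$. Since $\lambda(w_j)$ is the gradient of $F_j$ at $\lambda$, we obtain \eqref{koszul}.
\end{proof}

\subsection{Conclusion}\label{ss:end}

Forms over $\Lambda'$ are the $\Lambda$-linear maps to $\Lambda'$ from a direct sum of modules of coinvariants of $\Hom_\Lambda(C,\Lambda)$. The groups involved are finite subgroups of $\mathcal B^\times/\Q^\times\subset\mathrm{SL}_3(\Q)$, so their orders divide $24$. Let $\bM$ be the quotient of this sum by its $\Z_p$-torsion. By averaging, multiplication by $24$ on $\bM$ factors through a free $\Lambda$-module, and $24f_n$ defines a map $\alpha:\bM\to\Z/p^m$.

Let $\T_i\subset\mathrm{End}(\bM)$ be the $\Lambda$-algebra generated by the $T_q$ for $q\nmid Nn\ell'p$. It is reduced and flat over $\Z_p$. By Lemma~\ref{two}, $\alpha$ is divisible by only a bounded power of $p$. After decreasing $m$, its eigenvalues therefore define $\lambda:\T_i\to\Z/p^m$. Replace $\T_i$ and $\bM$ by their localisations at the corresponding maximal ideal.

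\begin{prop}\label{fitting}
The $r$th Fitting ideal of $\Omega_{\T_i/\Z_p}\otimes_\lambda\Z/p^m$ contains a bounded power of $p$.
\end{prop}

\begin{proof}
By the Jacquet--Langlands correspondence, the points of $\T_i$ are weight two newforms with trivial character. Let $\rho_i$ be the product of their Galois representations, with determinant $\epsilon$, and let $R_i$ be the $\T_i$-algebra it generates. At $\ell\mid n$, these representations are induced from tame characters of the unramified quadratic extension. At $\ell'$ they are Steinberg, twisted by an unramified character of fixed sign $s'=\pm1$. Hence in $R_i$ we have
\begin{equation}\label{relations}
\tr\Fr_\ell=0,\qquad\tr\Fr_{\ell'}=s'(\ell'+1),\qquad(\sigma_{\ell'}-1)(\Fr_{\ell'}-s')=0.
\end{equation}
Also $u_\ell+2$ is the trace of an inertia element at $\ell$, so $\T_i$ is generated by traces.

By Lemma~\ref{gens}, the module of differentials has a bounded number of generators. If the proposition fails, it therefore surjects onto $(\Z/p^{j_i})^{r+1}$ with $j_i\to\infty$. Let $\T$ and $R$ be the ultraproducts of the $\T_i$ and the $R_i$. We obtain a space of dimension $r+1$ of derivations $\T\to\Q_p$, and none of its non-zero elements kills all the traces of $\bG_\Q$.

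Each derivation gives a map $\T\to\Q_p[y]/(y^2)$. The base change of $R$ along it is a Cayley--Hamilton algebra whose residual determinant is that of the absolutely irreducible representation $V$. So it is a matrix algebra \cite[Thm.~2.22]{Che}, and we get an admissible deformation $(1+yc)\rho_E$ of $V$ that factors through $R$. The classes $c$ span a subspace of dimension $r+1$ in $\rH^1_{n\ell'}(\Q,\ad^0V)$. We check their local conditions.

The first two relations in \eqref{relations} give $\tr(c(\Fr)\tau)=0$ at the primes dividing $n\ell'$. So $c$ is transverse there. The third gives $c(\sigma_{\ell'})(\tau-s')=0$. At $q\in S$ with $q\neq p$, we have $\rH^1(\Q_q,\ad^0V)=\rH^1_f(\Q_q,\ad^0V)$ by purity.

The newforms have bounded conductor at $p$. Their representations thus become semistable over one fixed finite extension of $\Q_p$, with Hodge--Tate weights $0$ and $1$. Each finite quotient of a lattice in the deformation is, as a $G_{\Q_p}$-module, a quotient of a sum of copies of some $R_i$. By Liu's theorem \cite{Liu}, the deformation is potentially semistable. So $c$ lies in $\rH^1_g(\Q_p,\ad^0V)$, which equals $\rH^1_f$ by purity. This contradicts Proposition~\ref{adj}.
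\end{proof}

\begin{proof}[Proof of Theorem A]
By Lemma~\ref{lift} and Proposition~\ref{fitting}, there is a $\T_i$-linear map $\bM\to\T_i$ whose reduction under $\lambda$ is $p^af_n$, for a fixed $a$. We view it as a form $\tilde f$ over $\T_i$.

Every specialisation of $\tilde f$ to $\C$ is a Hecke eigenform, or zero. Since $\T_i$ is reduced and flat, the identity of Proposition~\ref{wald} holds for $\tilde f$ in $\T_i\otimes\cO_{\C_p}$, once the fixed denominator of $C_0$ is cleared. Apply $\lambda$ and pass to the limit. We obtain
\[
\lim\cP_{K,1}(f_n)^2\cP_{K,\eta_1}(f_n)^2=C_0\lim\cP_{K_1,1}(f_n)^2\cP_{K_1,\eta_K}(f_n)^2.
\]
The right side is non-zero by Lemma~\ref{two}. So $\cP_{K,1}(f_n)$ tends to a non-zero element of $\Z_p$, say of valuation $c$.

For almost all $i$, the integer $n_i$ is a product of $r$ Kolyvagin primes for $K$, and $M(n_i)\ge m_i$. By \eqref{period}, some homomorphism $E(K[n_i])\to\Z/p^{m_i}$ sends $P_{n_i}$ to an element of valuation $c$. For any integer $m$ with $c\le m\le m_i$, the point $P_{n_i}$ therefore has order at least $p^{m-c}$ modulo $p^m$. Since $m_i\to\infty$, the theorem follows.
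\end{proof}

\end{document}
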